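\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{An Application of the Theory of Physical Vacuum to Open Relativistic Membranes: Existence in Gevrey Class Two and Non-Existence Beyond It}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider timelike minimal submanifolds of Minkowski space with a free edge, which must move at the speed of light. For open strings the Cauchy problem is solved by d'Alembert's formula. For open membranes the equation degenerates at the edge, and the theory of closed membranes does not apply. The degeneracy is that of a gas touching the vacuum, with adiabatic exponent $-1$, so the edge can be regarded as the axis of a radial wave equation. Using this, we determine the Gevrey classes in which the problem is solvable, in every dimension at least two and every codimension. Solutions of class $C^{2,1}$ are unique, and all data of Gevrey class two have a smooth local solution. But generic $C^\infty$ data have no $C^{2,1}$ solution on any time interval, and the same is true in every Gevrey class of index greater than two.
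\end{abstract}

\section{Introduction}

This paper treats the motion of an open relativistic membrane, which obeys
\begin{align}
X_{tt}&=w\Delta X+\tfrac12\nabla w,\qquad w=1-|X_t|^2,\label{eq}\\
X_t\cdot dX&=0\label{gauge}
\end{align}
for $t\ge0$ and $x\in\Sigma$, with the boundary condition
\begin{equation}\label{bc}
w|_{\partial\Sigma}=0.
\end{equation}
Here $\Sigma$ is a compact oriented real-analytic submanifold of a Euclidean space, of dimension $p\ge2$ and with non-empty boundary, and $X(t,\cdot)$ is an immersion of $\Sigma$ into $\R^n$, $n>p$. The area element $dS$ and the operators $\nabla,\dv,\Delta$ belong to the induced metric $g$. Tangent vectors are identified with their images in $\R^n$.

By \eqref{gauge}, the map $(t,x)\mapsto(t,X)$ into Minkowski space induces the metric $-w\,dt^2+g$, and \eqref{eq} says that its mean curvature vanishes. The natural boundary conditions of the Nambu--Goto action forbid any flux of energy or momentum through the edge. They require that the edge be fixed in $\Sigma$ and that the tension $\sqrt w$ vanish on it, which is \eqref{bc}. For the physical background see \cite{CG,CT,Ho}.

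We call smooth data $(X,X_t)|_{t=0}=(X_0,X_1)$ \emph{admissible} if $X_0$ is an immersion, $X_1$ is normal to it, and $w_0=1-|X_1|^2$ satisfies
\begin{equation}\label{pv}
w_0>0\ \text{ in the interior},\qquad w_0=0,\quad dw_0\ne0\ \text{ on }\partial\Sigma.
\end{equation}
The last condition means that the acceleration of the edge is not zero. An example on the unit disc is $X_0=(x,0)$, $X_1=(0,0,|x|^2)$. By a \emph{solution} on $[0,T]$ we mean a family of immersions which satisfies \eqref{eq} and \eqref{gauge} and belongs to $C^{2,1}([0,T]\times\Sigma)$, that is, has Lipschitz second derivatives.

For a solution we have $w_t=-2wX_t\cdot\Delta X$ and $\partial_t\,dS=-X_t\cdot\Delta X\,dS$. Hence
\begin{equation}\label{w}
w=w_0\Big(\frac{dS}{dS_0}\Big)^2 .
\end{equation}
So \eqref{bc} persists, and the \emph{energy measure} $d\mu=w^{-1/2}dS$ is finite and independent of time.

\medskip
Two neighbouring problems are well understood. For an open string, $p=1$, the energy measure provides a coordinate in which \eqref{eq} is the linear wave equation with the Neumann condition \cite{GGRT}. All smooth data can then be evolved. For membranes without boundary and with $w>0$, the problem is strictly hyperbolic after a choice of gauge. Local existence is proved in \cite{AAR,Mi}, results at low regularity in \cite{AIT,MR}, and global existence near a plane in \cite{Br,Li}. All these works need a non-degenerate induced metric, and \eqref{bc} excludes this. For a free edge with $p\ge2$, analytic data can be treated by the Cauchy--Kovalevskaya theorem. Beyond that, we know of no general existence theorem, uniqueness theorem or counterexample.

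We shall prove the following.
\begin{itemize}
\item All admissible data of Gevrey class $2$ have a $C^\infty$ solution for a short time (Theorem \ref{T1}).
\item A solution is determined by its data (Theorem \ref{T2}).
\item Generic admissible $C^\infty$ data have no solution on any time interval. The same holds in the Gevrey class of each index $s>2$ (Theorem \ref{T3}).
\end{itemize}
Thus, unlike the open string, the open membrane has an ill-posed Cauchy problem, and the exact threshold of solvability is the Gevrey index $2$.

\medskip
Our starting point is an idea of Hsu, Lin, Makino and Yang \cite{HLMY}. They studied a one-dimensional gas with adiabatic exponent $\gamma\in(1,2]$ touching the vacuum. With $z$ the distance to the boundary and $z=r^2/4$, they wrote the principal part as
$$z\frac{\partial^2}{\partial z^2}+\frac N2\frac{\partial}{\partial z}=\frac{\partial^2}{\partial r^2}+\frac{N-1}{r}\frac{\partial}{\partial r},\qquad N=\frac{2\gamma}{\gamma-1}.$$
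This is the radial Laplacian in dimension $N$. In this picture $\partial/\partial z$ is an operator of second order, and they recovered the resulting loss of derivatives by the Nash--Moser theorem. See \cite{Ma} for a spherically symmetric version, and \cite{CS,IT,JM} for the well-posedness of the physical vacuum problem in several dimensions when $\gamma>1$.

A membrane is related to a gas with $\gamma=-1$, as Bordemann and Hoppe \cite{BH} found. The squared sound speed is $w$, and so \eqref{pv} is the physical vacuum condition. We therefore put
$$\triangle_N=w\Delta+\frac N2\nabla w\cdot\nabla .$$
Equation \eqref{eq} becomes $X_{tt}=\triangle_1X$. Since $N=1$, the variable $r$ turns the edge into the mirror of a reflection on a closed manifold, and this leads to the existence theorem. The dilatation of a perturbation is governed by $\triangle_3$, and this leads to the other two theorems.

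Let us explain why the Nash--Moser theorem cannot finish the argument here. Freeze the coefficients at a point of the edge, so that $w=z$ on a half space. A tangential, irrotational perturbation $y$ then satisfies
$$y_{tt}=\nabla(z\dv y)-\tfrac12\partial_zy .$$
Its dilatation $D=\dv y$ solves $D_{tt}=\triangle_3D$, which is a good wave equation. But there are also solutions with $D=0$, namely
$$y=e^{t\sqrt{k/2}}\,\nabla\big(e^{-kz}\cos kx^1\big),\qquad k>0 .$$
For $\gamma>1$ the coefficient of $\partial_zy$ is positive and such modes oscillate. For a membrane they grow. The edge is accelerated towards the interior and suffers a Rayleigh--Taylor instability. Related ill-posedness results for fluids with positive density at the interface are in \cite{Eb,GT,KL}. The main task is to pass from this model to non-existence near an arbitrary time-dependent solution.

Several of our tools are classical. The closed equation for the dilatation of a polytropic atmosphere goes back to Lamb \cite{La}. Adding the minors of the gradient to the unknowns is a device from elastodynamics \cite{Qi}. For energy estimates with a decreasing Gevrey radius see \cite{LO}, and for the method of logarithmic convexity see \cite{AN,KP}.

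\section{Preparatory analysis of the linearized problem}

Fix admissible data and their measure $\mu$. We write $\jb{\cdot,\cdot}$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mu)$. For any immersion $X\in C^{2,1}(\Sigma)$ we now \emph{define} $w$ by \eqref{w}, and we put $\mathfrak F(X)=\triangle_1X$. Every solution with energy measure $\mu$ satisfies the reduced equation
\begin{equation}\label{red}
X_{tt}=\mathfrak F(X).
\end{equation}
In a chart with $d\mu=\varrho\,dx$ we have $\mathfrak F(X)=\varrho^{-1}\partial_i(\varrho\,wg^{ij}\partial_jX)$. Here $wg^{ij}$ is $w_0/\det g_0$ times a cofactor of $g$. Therefore
\begin{equation}\label{poly}
\mathfrak F(X)=w_0\,\mathbb A(x,\partial X)\,\partial^2X+\mathbb B(x,\partial X),
\end{equation}
where $\mathbb A$ and $\mathbb B$ are polynomials in $\partial X$ with coefficients smooth up to $\partial\Sigma$.

Constants below depend on $\mu$, on the $C^{2,1}$ norm of $X$, and on a lower bound for $g$. By \eqref{pv} and \eqref{w},
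\begin{equation}\label{nd}
cw_0\le w\le Cw_0,\qquad |\nabla w|^2+w\ge c .
\end{equation}
For $N>0$, $u\in C^{1,1}$ and Lipschitz $v$, Green's formula has no boundary term:
\begin{equation}\label{green}
\int_\Sigma(\triangle_Nu)\,v\,w^{\frac N2-1}dS=-\int_\Sigma\nabla u\cdot\nabla v\,w^{\frac N2}dS .
\end{equation}

\begin{proposition}\label{P1}
A smooth family of immersions which satisfies \eqref{red} and has the given admissible data is a solution of \eqref{eq} and \eqref{gauge}.
\end{proposition}
Proof. Let $\theta$ be the tangential part of $X_t$, regarded as a one-form, and let $e=|X_t|^2+w-1$. By \eqref{w}, $w_t=2w(\dv\theta-X_t\cdot\Delta X)$. So \eqref{red} gives
$$\theta_t=\tfrac12de,\qquad e_t=2w^{1/2}\dv(w^{1/2}\theta).$$
For $I=\int(e^2+4w|\theta|^2)d\mu$ we obtain
$$I'=4\int\dv(e\,w^{1/2}\theta)\,dS+O(I)=O(I).$$
Since $I(0)=0$, both $e$ and $\theta$ vanish. $\square$

\medskip
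Let $Ly=-D\mathfrak F(X)y$ be the linearized operator, and let $\Pi$ be the projection onto the normal space of $X$. For $y:\Sigma\to\R^n$ put
$$G_{ij}=\partial_iy\cdot\partial_jX,\qquad D=g^{ij}G_{ij},\qquad \omega_{ij}=G_{ij}-G_{ji}.$$
We call $D$ the dilatation and $\omega$ the vorticity of $y$.

\begin{proposition}\label{P2}
For $y\in C^{1,1}$ and Lipschitz $y'$ we have $\jb{Ly,y'}=Q(y,y')$, where $Q$ is the symmetric bilinear form with
\begin{equation}\label{Q}
Q(y):=Q(y,y)=\int_\Sigma w\Big(2D^2+\tfrac12|\omega|^2+2|\Pi\nabla y|^2-|\nabla y|^2\Big)d\mu .
\end{equation}
\end{proposition}
Proof. Replacing $X$ by $X+\varepsilon y$ multiplies $\det g$, and hence $w$, by
$$1+2\varepsilon D+\varepsilon^2\big(2D^2-G_{ij}G^{ji}+|\Pi\nabla y|^2\big)+O(\varepsilon^3).$$
The first variation of $\frac12\int w\,d\mu$ is therefore $\int wD\,d\mu$. By \eqref{green} with $N=1$, this equals $-\jb{\mathfrak F(X),y}$, with no condition on $y$ at the boundary. So $\jb{Ly,y'}$ is the second variation. Finally, $G_{ij}G^{ji}=|G|^2-\frac12|\omega|^2$ and $|\nabla y|^2=|G|^2+|\Pi\nabla y|^2$. $\square$

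\medskip
The next proposition shows where the dimension $N=3$ comes from.

\begin{proposition}\label{P3}
Let $y\in C^{2,1}$, and let $F$ be the tangent vector field with components
$$F_j=\nabla_j(wD)-\tfrac12G_{ji}\nabla^iw .$$
Then
\begin{align}
-Ly&=F+\Pi\triangle_1y+O(w|\nabla y|),\label{L}\\
\Delta y\cdot\partial_jX&=\nabla_jD+O(|\nabla\omega|+|\nabla y|),\label{lap}\\
\dv F&=\triangle_3D+O(|\nabla\omega|+|\nabla y|).\label{divF}
\end{align}
\end{proposition}
Proof. The variation of $w$ is $2wD$. Since $\Delta X=g^{ij}\Pi\partial_i\partial_jX$, the variation of $w\Delta X$ is $w\Pi\Delta y+O(w|\nabla y|)$. The variation of $\frac12\nabla w=\frac12g^{ij}\partial_iw\,\partial_jX$ is
$$\nabla(wD)+\tfrac12\nabla^iw\,\partial_iy-\tfrac12(G_{ij}+G_{ji})\nabla^iw\,\nabla^jX
=F+\tfrac12\Pi(\nabla w\cdot\nabla y).$$
This proves \eqref{L}.

Next, $\nabla_lG_{ij}=\nabla_l\nabla_iy\cdot\partial_jX+O(|\nabla y|)$, and the Hessian of $y$ is symmetric. Hence
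$$\nabla^iG_{ij}=\Delta y\cdot\partial_jX+O(|\nabla y|),\qquad \nabla^iG_{ji}=\nabla_jD+O(|\nabla y|).$$
The left-hand sides differ by $\nabla^i\omega_{ij}$, which gives \eqref{lap}. It also follows that
$$\dv F=w\Delta D+2\nabla w\cdot\nabla D-\tfrac12\nabla w\cdot\nabla D+O(|\nabla\omega|+|\nabla y|),$$
which is \eqref{divF}. $\square$

\section{Existence of solutions in Gevrey class two}

Fix a finite atlas of analytic charts of $\Sigma$, defined on closed balls or half balls. For $s>1$ and $h>0$ put
$$|f|_{s,h}=\max_{\rm charts}\ \sup_{\alpha}\frac{\sup|\partial^\alpha f|}{h^{|\alpha|}\,(|\alpha|!)^s}.$$
The Gevrey class $G^s$ consists of the functions for which this is finite for some $h$.

\begin{theorem}\label{T1}
For all admissible data of class $G^2$ there are $T>0$ and a solution $X\in C^\infty([0,T]\times\Sigma)$ with these data.
\end{theorem}

We first solve a system on a torus which has no non-degeneracy condition at all.

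\begin{lemma}\label{L1}
Let $\mathcal A^j(x,P)$, $1\le j\le\ell$, be real symmetric matrices which are polynomials in $P$ with coefficients in $G^2(\mathbb T^\ell)$. Let $V$ denote the first $n$ components of $U$. For data in $G^2(\mathbb T^\ell)$, the system
\begin{equation}\label{sys}
U_t=\mathcal A^j(x,\partial X)\,\partial_jU,\qquad X_t=V
\end{equation}
has a $C^\infty$ solution on some $[0,T]\times\mathbb T^\ell$. It is a limit of Fourier--Galerkin approximations.
\end{lemma}
Proof. Let $\Lambda=(1-\sum\partial_j^2)^{1/2}$ and $\lambda=\lambda_0-\kappa t$, and put
$$\|u\|_q=\|\Lambda^qe^{\lambda\Lambda^{1/2}}u\|_{L^2}.$$
Choose $\lambda_0>0$ so small that these norms of the data and of the coefficients are finite for all $q$ when $\lambda\le\lambda_0$. Fix $q_0=\frac\ell2+2$ and $q=q_0+1$, and let $\mathcal M=\Lambda^qe^{\lambda\Lambda^{1/2}}$. In Appendix B we prove that, uniformly for $0\le\lambda\le\lambda_0$,
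\begin{align}
\|fu\|_\sigma&\le C_\sigma\big(\|f\|_{q_0}\|u\|_\sigma+\|f\|_\sigma\|u\|_{q_0}\big)\qquad(\sigma\ge0),\label{prod}\\
\|[\mathcal M,f]\partial_ju\|_{H^{-1/4}}&\le C\big(\|f\|_{q_0}\|u\|_{q+\frac14}+\|f\|_{q-\frac14}\|u\|_{q_0}\big).\label{comm}
\end{align}

Let $J$ be the projection onto the frequencies in a large ball centred at $0$. Apply $J$ to the data and to the right-hand side of \eqref{sys}. This gives a system of ordinary differential equations. For its solution put
$$\mathcal E=\|U\|_q^2+\|X\|_{q+\frac12}^2,\qquad \mathcal D=\|U\|_{q+\frac14}^2+\|X\|_{q+\frac34}^2 .$$
Below, $\Phi$ denotes non-decreasing positive functions independent of $J$ and $\kappa$. By \eqref{prod},
$$\|\mathcal A^j\|_{q_0}\le\Phi(\mathcal E),\qquad \|\mathcal A^j\|_{q-\frac14}\le\Phi(\mathcal E)\big(1+\|X\|_{q+\frac34}\big).$$
Since $J$ commutes with $\mathcal M$ and $\mathcal A^j$ is symmetric,
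$$\tfrac12\mathcal E'+\kappa\mathcal D=-\tfrac12\big((\partial_j\mathcal A^j)\mathcal MU,\mathcal MU\big)+\big([\mathcal M,\mathcal A^j]\partial_jU,\mathcal MU\big)+(V,X)_{q+\frac12}.$$
The last term is at most $\|V\|_{q+\frac14}\|X\|_{q+\frac34}$. Using \eqref{comm} for the middle term, we get
$$\tfrac12\mathcal E'+\kappa\mathcal D\le\Phi(\mathcal E)(1+\mathcal D).$$

Let $\mathcal E_0$ be the value of $\mathcal E$ for the unprojected data. Take $\kappa=\Phi(\mathcal E_0+1)$ and $T=\min(\lambda_0,1)/(2\kappa)$. As long as $\mathcal E\le\mathcal E_0+1$ we have $\mathcal E'\le2\kappa$, so this bound holds on $[0,T]$. There $\lambda\ge\lambda_0/2$. Hence the approximations and their time derivatives are bounded in every Sobolev space. A subsequence converges to a solution of \eqref{sys}, which is smooth in $t$ by the equation. $\square$

\medskip\noindent{\bf Proof of Theorem \ref{T1}.}
Let $\Sigma\subset\R^{\ell-1}$. Let $\tau$ be the tangent $p$-vector field of $\Sigma$ with $dS_0(\tau)=1$. By the Whitney extension theorem for Gevrey classes \cite{Bru}, a $G^2$ function on $\Sigma$ is the restriction of a compactly supported $G^2$ function on $\R^{\ell-1}$. We extend $X_0$, $X_1$, $w_0$ and $\tau$ in this way.

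We add a variable $r$ and consider the closed manifold
$$\hat\Sigma=\{(x,r):x\in\Sigma,\ \Theta=0\},\qquad \Theta=\tfrac12\big(r^2-w_0(x)\big).$$
It is smooth by \eqref{pv}. Let $\zeta(r)$ be an even $G^2$ cut-off function equal to $1$ on $[-1,1]$. For functions of $(x,r)$ define
$$\{f_1,\dots,f_p\}=\zeta(r)\,(\partial_r\wedge\tau)(d\Theta,df_1,\dots,df_p).$$
The coefficients of this bracket have compact support, so we may work on a large torus $\mathbb T^\ell$.

On $\hat\Sigma$ the bracket depends only on the restrictions of the $f_i$ to $\hat\Sigma$. For functions of $x$ alone it equals $r\,\tau(df_1,\dots,df_p)$ there. Hence on the sheet $r>0$, which we identify with the interior of $\Sigma$,
\begin{equation}\label{br}
\{f_1,\dots,f_p\}\,d\mu=df_1\wedge\dots\wedge df_p .
\end{equation}

Let $\mathfrak m(X)$ be the vector with components $\{X^{i_1},\dots,X^{i_p}\}$, $i_1<\dots<i_p$. Write its variation in the direction $y$ as $C^j(x,r,\partial X)\partial_jy$, where the $C^j$ are matrices polynomial in $\partial X$. Each component of $C^j\partial_jy$ is a sum of brackets in which one component of $X$ is replaced by that of $y$. Each component of $(C^j)^{\sf T}\partial_jm$ is a sum of brackets in which one component of $X$ is replaced by a component of $m$.

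On the sheet $r>0$, \eqref{br} gives $|\mathfrak m(X)|^2=(dS/d\mu)^2=w$. By \eqref{br} and Stokes' theorem, the first variation of $\frac12\int w\,d\mu$ for compactly supported $y$ is
$$\int\mathfrak m\cdot C^j\partial_jy\,d\mu=-\int y\cdot(C^j)^{\sf T}\partial_j\mathfrak m\,d\mu .$$
Comparing with the proof of Proposition \ref{P2}, we find that $\mathfrak F(X)=(C^j)^{\sf T}\partial_j\mathfrak m(X)$ on that sheet.

We now apply Lemma \ref{L1}, with $U=(V,m)$, to
$$V_t=(C^j)^{\sf T}\partial_jm,\qquad m_t=C^j\partial_jV,\qquad X_t=V,$$
with data $X=X_0(x)$, $V=X_1(x)$, $m=\mathfrak m(X_0)$. The second equation says that $m-\mathfrak m(X)$ is constant in time, so $m=\mathfrak m(X)$. The reflection $r\mapsto-r$ changes the sign of the bracket. Hence the system, its data and its Galerkin approximations are invariant under this reflection combined with $m\mapsto-m$. So $X$ is even in $r$.

Near $\partial\Sigma$ take coordinates $(x',w_0)$ on $\Sigma$. Then $(x',r)$ are coordinates on $\hat\Sigma$, and $w_0=r^2$. A smooth function which is even in $r$ is a smooth function of $r^2$ and of the other variables \cite{Wh}. Thus the restriction of $X$ to $\hat\Sigma$ defines an element of $C^\infty([0,T]\times\Sigma)$. After decreasing $T$, it is a family of immersions. It satisfies \eqref{red} in the interior, and hence on $\Sigma$. Proposition \ref{P1} completes the proof. $\square$

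\section{Uniqueness and non-existence of solutions}

For $2<s<\infty$ let $G^{(s)}\subset G^s$ be the Fr\'echet space of functions with $|f|_{s,h}<\infty$ for every $h>0$. Put $G^{(\infty)}=C^\infty(\Sigma)$. Differentiation, multiplication and composition with real-analytic functions are continuous operations in these spaces, by the formulas of Leibniz and Fa\`a di Bruno.

Let $\mathfrak D^s$ be the set of admissible data with components in $G^{(s)}$. The conditions $X_1\cdot dX_0=0$ and $w_0|_{\partial\Sigma}=0$ define a closed set, in which the remaining conditions are open. So $\mathfrak D^s$ is a Baire space.

\begin{theorem}\label{T2}
Two solutions on $[0,T]$ with the same admissible data coincide.
\end{theorem}

\begin{theorem}\label{T3}
Let $2<s\le\infty$. The data in $\mathfrak D^s$ which have a solution on $[0,T]$ for some $T>0$ form a set of the first category. In particular, the data with no solution are dense in $\mathfrak D^s$.
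\end{theorem}

Both theorems come from one differential inequality. Fix a reference metric $\bar g$ on $\Sigma$. Let $\mathcal S(M,T)$ be the set of solutions on $[0,T]$ with $C^{2,1}$ norm at most $M$ and with $g\ge M^{-1}\bar g$. Put
$$K(y)=\|w\nabla^2y\|+\|\nabla y\|+\|y\|.$$
As in \cite{HLMY}, an unweighted first derivative counts here as a derivative of second order.

\begin{lemma}\label{L2}
Let $\mu$ be the energy measure of admissible data, and let $M\ge1$. There are $\delta,C_1>0$, depending only on $\mu$ and $M$, with the following property. Let $T\le\delta$, and let $X,\tilde X\in\mathcal S(M,T)$ both have energy measure $\mu$. Put $y=\tilde X-X$ and
$$a=\|y_t\|,\quad b=\|y_{tt}\|,\quad d_0=K(y(0))+a(0),\quad E_0=b(0)^2+Q(y_t(0)),$$
where $K$ and $Q$ refer to $X$. Suppose $\sup|\nabla y(0)|\le\delta$. Then $b(0)\le C_1d_0$. If moreover $E_0\le-C_1d_0^2$, then $\nu=a'/a$ is locally Lipschitz on the set $\{a>0\}$, and almost everywhere on it
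\begin{equation}\label{nu}
\nu'\ge-C_1(1+|\nu|)+\frac{|E_0|}{2a^2}.
\end{equation}
\end{lemma}

We postpone the proof of this lemma to Section 5.

\medskip\noindent{\bf Proof of Theorem \ref{T2}.}
The two solutions have the same energy measure and belong to some $\mathcal S(M,T)$. It suffices to treat successive intervals of length at most $\delta$. On the first one $d_0=0$ and $E_0=0$, so \eqref{nu} holds. Suppose $a(t_1)>0$, and let $t_0$ be the last zero of $a$ before $t_1$. Integrating \eqref{nu} backwards from $t_1$, we see that $\nu$ is bounded above on $(t_0,t_1]$. Then $\log a$ is bounded below there, which contradicts $a(t_0)=0$. Hence $y_t=0$ and $y=0$. $\square$

\medskip
For Theorem \ref{T3} we need perturbations which satisfy the constraints exactly, keep the energy measure, and make $Q$ very negative.

\begin{proposition}\label{P4}
Let $(X_0,X_1)\in\mathfrak D^s$ and $1/s<\vartheta<1/2$, and put $\varepsilon=\exp(-k^\vartheta)$. For large $k$ there are data $(\tilde X_0,\tilde X_1)\in\mathfrak D^s$, with the same energy measure, which converge to $(X_0,X_1)$ in $G^{(s)}$ as $k\to\infty$ and satisfy
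\begin{gather*}
K(\tilde X_0-X_0)\le C\varepsilon k^{3/4},\qquad
c\varepsilon k^{3/4}\le\|\tilde X_1-X_1\|\le C\varepsilon k^{3/4},\\
Q(\tilde X_1-X_1)\le-c\,\varepsilon^2k^{5/2}.
\end{gather*}
The constants $c,C>0$ are independent of $k$.
\end{proposition}
Proof. Take an analytic chart $(x^1,\dots,x^{p-1},z)$, $z\ge0$, centred at a point of $\partial\Sigma$, in which $g_0$ is the identity at the origin. This is where we use $p\ge2$. Let $\chi\in G^{3/2}$ be a cut-off function with $\chi(0)=1$, supported in a small neighbourhood of the origin on which $|X_1|\ge\frac12$. Put
$$\varphi=\chi\,e^{-kz}\cos kx^1,\qquad \tilde X_0=X_0+\varepsilon\varphi X_1,\qquad \tilde w_0=w_0\Big(\frac{d\tilde S_0}{dS_0}\Big)^2 .$$
In that neighbourhood define
$$\tilde X_1=(1-\tilde w_0)^{1/2}\,\frac{\tilde\Pi X_1}{|\tilde\Pi X_1|},$$
where $\tilde\Pi$ is the normal projection of $\tilde X_0$. Off the support of $\chi$ this equals $X_1$, and we put $\tilde X_1=X_1$ elsewhere. For large $k$ these data are admissible, and $1-|\tilde X_1|^2=\tilde w_0$. So their energy measure is $\mu$.

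Since $k^j/(h^jj!^s)\le\exp(s(k/h)^{1/s})$ and $\vartheta>1/s$, we have $\varepsilon\varphi\to0$ in $G^{(s)}$. For $s=\infty$ this is clear. As $\tilde X_1$ is an analytic function of $X_1$, $\partial X_0$ and $\partial\tilde X_0$, the data converge in $G^{(s)}$.

We expand $\tilde X_1$ in $\varepsilon$. By $\tilde X_1\cdot d\tilde X_0=0$, the tangential part of the first-order term is the vector dual to $-X_1\cdot d(\varphi X_1)$. The first-order variation of $\Pi X_1$ is tangential. So the normal part comes only from the variation of $w_0$, which is $-2\varphi w_0X_1\cdot\Delta X_0$. Thus
$$\tilde X_1-X_1=\varepsilon\xi+O(\varepsilon^2k^3)\ \text{ in }C^1,\qquad \xi=-|X_1|^2\nabla\varphi+\varphi B,$$
with a smooth $B$ independent of $k$.

In the chart, $w_0$ is comparable to $z$, and $d\mu$ to $z^{-1/2}dx\,dz$. Also $\int_0^\infty z^\beta e^{-2kz}dz=c_\beta k^{-\beta-1}$. It follows that $K(\varphi X_1)\le Ck^{3/4}$, and that $\|\xi\|$ is comparable to $k^{3/4}$.

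For the field $\xi$ we have $G=-|X_1|^2\nabla^2\varphi+O(ke^{-kz})$, while $\omega$ and $\Pi\nabla\xi$ are $O(ke^{-kz})$. The Euclidean Hessian of $e^{-kz}\cos kx^1$ has trace zero and squared norm $2k^4e^{-2kz}$. So, if the support of $\chi$ is small enough,
$$2(\Delta\varphi)^2-|\nabla^2\varphi|^2\le-k^4\chi^2e^{-2kz}+Ck^3e^{-2kz}.$$
By \eqref{Q}, $Q(\xi)\le-ck^{5/2}+Ck^{3/2}$. The term $O(\varepsilon^2k^3)$ is negligible. $\square$

\medskip\noindent{\bf Proof of Theorem \ref{T3}.}
Let $\mathfrak D_j$ be the set of data in $\mathfrak D^s$ which have a solution in $\mathcal S(j,1/j)$. All data which have a solution belong to some $\mathfrak D_j$. A sequence in $\mathcal S(j,1/j)$ has a subsequence converging in $C^2$ to an element of the same set, so $\mathfrak D_j$ is closed. We show that it has no interior point.

Let $(X_0,X_1)\in\mathfrak D_j$, with solution $X$. Suppose that the data of Proposition \ref{P4} belong to $\mathfrak D_j$ for arbitrarily large $k$, with solutions $\tilde X$. Apply Lemma \ref{L2} with $M=j$ and $T=\min(\delta,1/j)$. All constants below are independent of $k$. For large $k$,
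$$d_0+b(0)\le Ca(0),\qquad E_0\le-ck\,a(0)^2 .$$
Hence \eqref{nu} holds, and $|\nu(0)|\le b(0)/a(0)\le C$.

By \eqref{nu}, $\nu$ is bounded below by a constant as long as $a>0$. So $a>0$ on $[0,T]$, and $\tilde\nu=\nu+C_2\ge1$ for a suitable $C_2$. Then \eqref{nu} gives
\begin{equation}\label{nut}
\tilde\nu'\ge-C\tilde\nu+ck\,\frac{a(0)^2}{a^2}.
\end{equation}

Put $t_k=k^{-1/2}$. If $a\le e\,a(0)$ on $[0,t_k]$, then \eqref{nut} gives $\tilde\nu(t_k)\ge c\sqrt k$. Otherwise $\nu\ge\sqrt k$ at some point of $[0,t_k]$, by the mean value theorem. In both cases \eqref{nut} implies that $\tilde\nu\ge c\sqrt k$ on $[t_k,T]$. Therefore
$$a(T)\ge c\,a(0)\,e^{cT\sqrt k}\ge c\,k^{3/4}\exp\big(cT\sqrt k-k^\vartheta\big).$$
This tends to infinity, because $\vartheta<1/2$. But $a(T)$ is bounded, since both solutions belong to $\mathcal S(j,1/j)$. This contradiction shows that $(X_0,X_1)$ is a limit of data outside $\mathfrak D_j$. Baire's theorem gives the last assertion. $\square$

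\begin{remark}
The proof shows that every solution with admissible data is unstable, including the analytic ones. There are data converging to its data in $C^\infty$ whose solutions, if they exist, do not stay in any one set $\mathcal S(M,T)$. The theorem does not exclude weak solutions below $C^{2,1}$. It says nothing about edges which carry mass or are attached to another brane.
\end{remark}

\section{Estimate of the difference of two solutions}

In this section we prove Lemma \ref{L2}. Constants depend only on $\mu$ and $M$. The norms $K$ at different times are uniformly equivalent.

\subsection{Elliptic a priori estimates}

We use two weighted inequalities, which are proved in Appendix A:
\begin{align}
\|u\|&\le C\big(\|w\nabla u\|+\|\sqrt w\,u\|\big),\label{hardy}\\
K(u)&\le C\big(\|\triangle_1u\|+\|u\|\big).\label{scalar}
\end{align}
Although $Q$ is unbounded in both directions, $L$ is elliptic modulo the vorticity, in the following sense.

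\begin{proposition}\label{P5}
For $y\in C^{2,1}(\Sigma)$ put $\Omega(y)=\|\omega\|+\|w\nabla\omega\|$. Then
$$K(y)\le C\big(\|Ly\|+\Omega(y)+\|y\|\big).$$
\end{proposition}
Proof. Put $H=\|Ly\|+\Omega(y)+\|\sqrt w\,\nabla y\|$. In \eqref{L}, the field $F$ is tangential and $\Pi\triangle_1y$ is normal. So
$$\|F\|+\|\Pi\triangle_1y\|\le CH .$$
Multiply \eqref{divF} by $Dw^{1/2}$ and integrate with respect to $dS$. On the left we integrate by parts, and on the right we use \eqref{green} with $N=3$. This gives
$$\|w\nabla D\|^2\le\jb{F,\ w\nabla D+\tfrac12D\nabla w}+C\|D\|\big(\|w\nabla\omega\|+\|w\nabla y\|\big).$$
The right-hand side is at most $CH(\|w\nabla D\|+\|D\|)$. By \eqref{hardy}, $\|D\|\le C(\|w\nabla D\|+H)$. Hence
$$\|w\nabla D\|+\|D\|\le CH .$$

By \eqref{lap} and the definition of $F$, the tangential part of $\triangle_1y$ has components
\begin{align*}
\triangle_1y\cdot\partial_jX&=w\,\Delta y\cdot\partial_jX+\tfrac12G_{ij}\nabla^iw\\
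&=w\nabla_jD+\nabla_j(wD)-F_j+O\big(|\omega|+w|\nabla\omega|+w|\nabla y|\big).
\end{align*}
Therefore $\|\triangle_1y\|\le CH$. By \eqref{green}, $\|\sqrt w\,\nabla y\|^2\le\|\triangle_1y\|\,\|y\|$. So the last term of $H$ can be absorbed, at the cost of $C\|y\|$. Now apply \eqref{scalar} to each component of $y$. $\square$

\subsection{Estimates for evolutions}

Let $X$, $\tilde X$ and $y$ be as in Lemma \ref{L2}, with $\delta\le1$. Both solutions satisfy \eqref{red} with the same $\mathfrak F$. Put
$$\xi=y_t,\qquad \beta(t)=\int_0^tb^2,\qquad K=K(y(t)).$$
Then
\begin{equation}\label{triv}
a\le d_0+\sqrt\beta,\qquad \|y\|\le2d_0+\sqrt\beta .
\end{equation}

\begin{proposition}\label{P6}
If $\delta$ is small, then $b\le CK$ and $K\le C(b+d_0+\sqrt\beta)$.
\end{proposition}
Proof. By \eqref{poly},
$$y_{tt}+Ly=O\big(|\nabla y|(|\nabla y|+w|\nabla^2y|)\big).$$
This gives $b\le CK$. Since $\sup|\nabla y|\le C\delta$ on $[0,T]$, it also gives $\|Ly\|\le b+C\delta K$. For small $\delta$, Proposition \ref{P5} yields
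$$K\le C\big(b+\Omega(y)+\|y\|\big).$$

By \eqref{gauge}, the tensor $\partial_iX_t\cdot\partial_jX=-X_t\cdot\partial_i\partial_jX$ is symmetric, and the same holds for $\tilde X$. So their difference $\partial_i\xi\cdot\partial_jX+\partial_i\tilde X_t\cdot\partial_jy$ is symmetric. It follows that
$$\partial_t\omega_{ij}=\partial_iy\cdot\partial_j(X_t+\tilde X_t)-\partial_jy\cdot\partial_i(X_t+\tilde X_t).$$
Hence $\Omega(y(t))\le C(d_0+\int_0^tK)$. Together with \eqref{triv}, this gives
$$K\le C\Big(b+d_0+\sqrt\beta+\int_0^tK\Big).$$
Since $\int_0^tb\le\sqrt\beta$, Gronwall's lemma completes the proof. $\square$

\medskip
In particular, $b(0)\le Cd_0$, and
\begin{equation}\label{Kab}
Ka+\int_0^tKb\le C\big(ab+\beta+d_0^2\big).
\end{equation}
Differentiating \eqref{red} in time for both solutions, we get almost everywhere
$$\xi_{tt}+L\xi=R,\qquad R=\big(D\mathfrak F(\tilde X)-D\mathfrak F(X)\big)\tilde X_t .$$
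The derivatives of $\tilde X_t$ up to second order are bounded. So \eqref{poly} shows that $|R|\le C(|\nabla y|+w|\nabla^2y|)$, and therefore $\|R\|\le CK$.

\begin{proposition}\label{P7}
The function $E=b^2+Q(\xi)$ satisfies $E(t)\le E_0+C(ab+\beta+d_0^2)$.
\end{proposition}
Proof. The function $E$ is Lipschitz. The coefficients of $Q$ are $w_0$ times Lipschitz functions of time. By Proposition \ref{P2},
$$E'\le2\jb{R,\xi_t}+C\|\sqrt w\,\nabla\xi\|^2\le CKb+C\,\mathcal B(\xi,\xi),$$
where $\mathcal B(u,v)=\int w\,\nabla u\cdot\nabla v\,d\mu$ is formed with $w$ and $g$ at time $0$. This form does not depend on time, so
$$\mathcal B(\xi,\xi)=\frac d{dt}\mathcal B(y,\xi)-\mathcal B(y,\xi_t).$$
By \eqref{green}, $|\mathcal B(y,v)|\le CK\|v\|$. Thus
$$\int_0^t\mathcal B(\xi,\xi)\le C\Big(Ka+d_0^2+\int_0^tKb\Big),$$
and the assertion follows from \eqref{Kab}. $\square$

\medskip\noindent{\bf Proof of Lemma \ref{L2}.}
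We have already shown that $b(0)\le Cd_0$. The function $a^2$ is of class $C^{1,1}$, and
$$(a^2)''=2b^2-2Q(\xi)+2\jb{R,\xi}=4b^2-2E+2\jb{R,\xi}.$$
By Proposition \ref{P7} and \eqref{Kab},
\begin{equation}\label{a2}
(a^2)''\ge4b^2-2E_0-C\big(ab+\beta+d_0^2\big).
\end{equation}

Suppose $E_0\le0$, and integrate \eqref{a2} from $0$ to $t$. We have $|(a^2)'|\le2ab$ and $a(0)b(0)\le Cd_0^2$. By \eqref{triv}, $\int_0^t(ab+\beta)\le C\sqrt t\,(\beta+d_0^2)$. Hence
$$4\beta\le2ab+Cd_0^2+C\sqrt\delta\,\beta .$$
For small $\delta$ this gives $\beta\le C(ab+d_0^2)$. Insert this in \eqref{a2}. If $C_1$ is large and $E_0\le-C_1d_0^2$, we obtain
$$(a^2)''\ge4b^2-Cab+|E_0| .$$
Where $a>0$ we have $\nu=(a^2)'/(2a^2)$ and $b/a\ge|\nu|$. Write $b/a=|\nu|+\eta$ with $\eta\ge0$. Then
$$\nu'=\frac{(a^2)''}{2a^2}-2\nu^2\ge2\eta^2-C\eta-C|\nu|+\frac{|E_0|}{2a^2}.$$
Since $2\eta^2-C\eta\ge-C^2/8$, this is \eqref{nu}, after increasing $C_1$. $\square$

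\bigskip\noindent{\bf\Large Appendix}

\medskip\noindent{\bf A. Weighted inequalities}

\medskip\noindent
We use the identity
\begin{equation}\label{rel}
\int w^{1/2}\,\nabla w\cdot\nabla f\,dS=-\int\Big(\tfrac12|\nabla w|^2+w\Delta w\Big)f\,d\mu ,
\end{equation}
which holds for Lipschitz $f$.

\medskip\noindent{\bf Proof of \eqref{hardy}.}
Take $f=u^2$ in \eqref{rel}. By \eqref{nd},
$$\|u\|^2\le C\big(\|w\nabla u\|\,\|u\|+\|\sqrt w\,u\|^2\big),$$
and the assertion follows. $\square$

\medskip\noindent{\bf Proof of \eqref{scalar}.}
Let $u\in C^{2,1}$. We use \eqref{green} with $v=\nabla w\cdot\nabla u$, and then \eqref{rel} with $f=|\nabla u|^2$. This gives
\begin{align*}
\jb{\triangle_1u,\nabla w\cdot\nabla u}&=-\int w^{1/2}\Big(\tfrac12\nabla w\cdot\nabla|\nabla u|^2+\nabla^2w(\nabla u,\nabla u)\Big)dS\\
&=\tfrac14\int|\nabla w|^2|\nabla u|^2d\mu+O\big(\|\sqrt w\,\nabla u\|^2\big).
\end{align*}
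Now $\|\sqrt w\,\nabla u\|^2\le\|\triangle_1u\|\,\|u\|$. By \eqref{nd} we get $\|\nabla u\|\le C(\|\triangle_1u\|+\|u\|)$. The same bound follows for $\|w\Delta u\|$.

Finally, multiply Bochner's identity
$$|\nabla^2u|^2=(\Delta u)^2-{\rm Ric}(\nabla u,\nabla u)+\dv\big(\nabla^2u\,\nabla u-\Delta u\,\nabla u\big)$$
by $w^{3/2}$, and integrate by parts. The Ricci tensor is bounded by the Gauss equation. We obtain
$$\|w\nabla^2u\|^2\le\|w\Delta u\|^2+C\|\nabla u\|^2+C\|w\nabla^2u\|\,\|\nabla u\|,$$
which completes the proof. $\square$

\medskip\noindent{\bf B. Products and commutators in Gevrey norms}

\medskip\noindent
Write $\jb\zeta=(1+|\zeta|^2)^{1/2}$ and $W(\zeta)=\exp(\lambda\jb\zeta^{1/2})$. Then $W(\zeta+\eta)\le W(\zeta)W(\eta)$.

\medskip\noindent{\bf Proof of \eqref{prod}.}
We have $\jb{\zeta+\eta}^\sigma\le C_\sigma(\jb\zeta^\sigma+\jb\eta^\sigma)$. Apply Young's inequality to the Fourier coefficients, and note that $\jb\zeta^{-q_0}$ is square summable. $\square$

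\medskip\noindent{\bf Proof of \eqref{comm}.}
Let $\zeta$ be the frequency of $f$ and $\eta$ that of $u$. With $\mathcal M(\eta)=\jb\eta^qW(\eta)$, we must estimate
$$\Gamma=\jb{\zeta+\eta}^{-1/4}\,|\mathcal M(\zeta+\eta)-\mathcal M(\eta)|\,|\eta| .$$
Suppose first that $|\zeta|\le|\eta|/2$. Since $|\nabla\mathcal M(\eta)|\le C\jb\eta^{q-1/2}W(\eta)$, the mean value theorem gives
$$\Gamma\le C\jb\zeta\jb\eta^{q+1/4}W(\zeta)W(\eta).$$
Suppose next that $|\zeta|>|\eta|/2$. Then $\mathcal M(\zeta+\eta)+\mathcal M(\eta)\le C\jb\zeta^qW(\zeta)W(\eta)$. Also $\jb{\zeta+\eta}^{-1/4}\le C\jb\zeta^{-1/4}\jb\eta^{1/4}$. Hence
$$\Gamma\le C\jb\zeta^{q-1/4}\jb\eta^{5/4}W(\zeta)W(\eta).$$
As $q_0-\frac54>\frac\ell2$, Young's inequality gives \eqref{comm}. $\square$

\end{document}
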